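\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Common divisors of $S$-units on complex curves]{An almost linear bound for greatest common divisors of $S$-units on complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u,v$ be $S$-units of degree at most $H$ on a complex curve of genus $g$, multiplicatively independent modulo constants, and let $\chi=2g-2+\#S$. We prove that $u-1$ and $v-1$ have $O(\chi(\log 2H)^{12})$ common zeros, with an absolute implied constant. This replaces the power of the degree in the bound $O(H^{2/3}\chi^{1/3})$ of Corvaja and Zannier by a power of its logarithm, and it is optimal up to the logarithmic factor. The proof counts integer points on the curve parametrized by $(\log u,\log v)$, using a conformal metric adapted to its osculating spaces.
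\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Bounds for greatest common divisors have become a basic tool in Diophantine geometry. Bugeaud, Corvaja and Zannier~\cite{BCZ} showed that $\gcd(a^n-1,b^n-1)$ grows subexponentially for multiplicatively independent integers $a,b$, and Silverman~\cite{Sil} interpreted such estimates as cases of Vojta's conjecture for blow-ups. For two fixed independent complex polynomials, Ailon and Rudnick~\cite{AR} proved that the corresponding common divisor has bounded degree.

Geometric applications need estimates in which the curve also varies. Let $X$ be a smooth connected complex projective curve of genus $g$. Let $u,v\in\C(X)^*$ be \emph{independent}, meaning that $u^av^b$ is nonconstant for all $(a,b)\in\Z^2\setminus\{0\}$. Let $S\subset X$ be a finite set containing their zeros and poles, and put
\[
\chi=2g-2+\#S,\qquad H=\max(\deg u,\deg v),
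\]
\[
G(u,v)=\sum_{u(x)=v(x)=1}\min\bigl(\ord_x(u-1),\ord_x(v-1)\bigr).
\]
The forms $du/u$ and $dv/v$ are linearly independent sections of a line bundle of degree $\chi$, so $\chi\ge1$. By means of a Wronskian, Corvaja and Zannier~\cite[Corollary~2.3]{CZ08} proved that
\begin{equation}\label{eq:CZ}
G(u,v)\le 3\sqrt[3]{2}\,(\deg u\cdot\deg v\cdot\chi)^{1/3}.
\end{equation}
This inequality underlies their cases of Vojta's conjecture over function fields and their $abcd$ theorem~\cite{CZ11}. The example $u=t^n$, $v=2-t^n$ has $G(u,v)=\chi=n$, so the dependence on $\chi$ is at least linear. The problem we address is whether a positive power of $H$ is needed at all.

Dolce and Zucconi~\cite{DZ} recently studied the analogous question for the multiplicity of a point on a curve of geometric genus $g\ge 2$ and degree $N$ in an abelian variety. They regard the branches through the point as lattice points, as in the method of Pila and Zannier~\cite{PZ}, and apply the counting theorem of~\cite{BNZ}. They obtain a bound $c(g)(1+\log N)^{\alpha(g)}$, with $c(g)$ and $\alpha(g)$ unspecified. Their bound that is explicit in the genus is $O(N^{2/3}g^{1/3})$, of the same shape as~\eqref{eq:CZ}.

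For units we show that polylogarithmic growth in the degree and linear growth in $\chi$ hold at the same time.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $X$, $S$ and independent $u,v$ as above,
\[
G(u,v)\le C\,\chi\,(\log 2H)^{12}.
\]
\end{theorem}

This is stronger than~\eqref{eq:CZ} as soon as $\deg u\cdot\deg v$ exceeds a constant times $\chi^2(\log 2H)^{36}$. We give two consequences.

\begin{corollary}\label{cor:torsion}
Let $\Gamma\subset(\C^*)^2$ be an irreducible curve of degree $\delta$ which is not a translate of a subtorus, and let $-\chi$ be the Euler characteristic of its normalization. The multiplicities of $\Gamma$ at the $N$-torsion points add up to $O(\chi(\log 2N\delta)^{12})$. Every point of $\Gamma$ has multiplicity $O(\chi(\log2\delta)^{12})$.
\end{corollary}

\begin{corollary}\label{cor:abcd}
If $u,v$ are independent and $1+u+v\ne0$, then $1+u+v$ has $O(\chi(\log 2H)^{12})$ distinct multiple zeros.
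\end{corollary}

To describe the argument, write $u=e^{2\pi iz}$ and $v=e^{2\pi iw}$. The common zeros become integer points on a transcendental curve in $\C^2$. As in the work of Bombieri and Pila~\cite{BP}, the integer points on a small piece of this curve lie on an auxiliary algebraic curve. The difficulty is that the two curves may be extremely close, and then no local estimate controls their intersections. We measure this closeness with osculating spaces and divide the points into three types. Points of type~I have no good coordinate neighborhood. Near a point of type~II, no auxiliary curve through the point is too close. Points of type~III lie in regions of very close contact. We prove that these regions do not overlap, and we count the points inside them by a flux through their boundary. Theorem~\ref{thm:main} is obtained by adding the bounds for the three types, given in Propositions~\ref{prop:I}, \ref{prop:II} and~\ref{prop:III}.

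Section~\ref{sec:surfaces} contains general estimates on Riemann surfaces of bounded curvature. In Section~\ref{sec:defining} we construct the metric and the contact function, and define the three types. Section~\ref{sec:contact} establishes the properties of the contact function, and Section~\ref{sec:count} carries out the count. Two analytic lemmas are proved in the appendices.

We have not tried to optimize the exponent $12$, and we do not know whether the logarithm can be removed. We make no claim for abelian varieties. Characteristic zero is essential: in characteristic $p$, the functions $t^{p-1}$ and $(1-t)^{p-1}$ have $\chi=1$ and $G=p-2$.

\section{Results on surfaces of bounded curvature}\label{sec:surfaces}

The letter $C$ denotes positive absolute constants, which may change from line to line. We write $\D_r=\{t\in\C:|t|<r\}$ and normalize $dd^c$ so that $dd^c\log|t|$ is the unit mass at $0$. On a surface with a conformal metric, $ds$, $dA$ and $\kappa$ are the length element, the area form and the curvature. We denote by $|E|$ the area of a set $E$, by $E^r$ its open $r$-neighborhood, and by $B(y,r)$ an open ball.

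The following lemma is proved in Appendix~\ref{app:metric}.

\begin{lemma}\label{lem:metric}
Let $Y=X\setminus S$, with $S\neq\emptyset$ and $\chi\ge1$. Let $\theta\neq0$ be a form on $Y$ which is locally $dd^c\log\|f\|$, for a nowhere vanishing holomorphic map $f$ to a Hermitian space. Assume that the ratio of $\theta$ to the hyperbolic area form tends to $0$ at $S$. Then $Y$ has a complete conformal metric with
\[
-1\le\kappa\le4,\qquad \pi\theta\le dA,\qquad |Y|=2\pi\chi+5\pi\int_Y\theta .
\]
\end{lemma}

In the rest of this section, $M$ is a Riemann surface, possibly disconnected, with a complete conformal metric such that $|\kappa|\le10^{-6}$. Nothing is assumed about the injectivity radius. We use the Rauch comparison theorem, and the Bishop--Gromov inequality in the form
\begin{equation}\label{eq:BG}
|B(y,1000)|\le C|B(y,1)|;
\end{equation}
see~\cite{Cha}.

\begin{lemma}\label{lem:chart}
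For every $y\in M$ there is a holomorphic map $\psi_y:\D_{100}\to M$ with $\psi_y(0)=y$ and $\frac12|dt|\le\psi_y^*ds\le2|dt|$. For $r\le50$, paths from $y$ of length less than $r$ lift to paths from $0$ in $\D_{2r}$. Distinct geodesics from $y$ of length less than $1$ have lifts with distinct endpoints.
\end{lemma}

\begin{proof}
The map $\exp_y$ is a local diffeomorphism on the closed ball $B\subset T_yM$ of radius $200$. Give $B$ the pulled back metric. By comparison, the distance $r$ to the center satisfies $\Delta r^2\ge2$. Solve $\Delta f=\kappa$ with $f=0$ on $\partial B$. The maximum principle, applied to $\pm f+10^{-6}r^2/2$, gives $|f|\le1/50$. The metric $e^fds$ is flat, and its distance from the center to $\partial B$ exceeds $100$. Its exponential map is therefore an isometric immersion $\D_{100}\to B$, which we take to preserve orientation. Composing with $\exp_y$ gives $\psi_y$. Paths lift because $|dt|\le2\psi_y^*ds$. The last claim holds because distinct geodesics already have distinct endpoints in $B$.
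\end{proof}

We call $\psi_y$ the \emph{chart} at $y$, although it need not be injective. The next lemma turns estimates in charts into global ones.

\begin{lemma}\label{lem:average}
Let $\nu$ be a positive Radon measure on $M$ and $E$ a Borel set. If $(\psi_y^*\nu)(\D_2)\le m$ for all $y\in E^1$, then $\nu(E)\le Cm|E^1|$.
\end{lemma}

\begin{proof}
Let $n(y,y')=n(y',y)$ be the number of geodesics of length less than $1$ from $y$ to $y'$. The integral $\int n(y,y')\,dA(y)$ is the pulled back area of the unit ball in $T_{y'}M$, so it is at least $1$. By Lemma~\ref{lem:chart}, $\int n(y,y')\,d\nu(y')\le(\psi_y^*\nu)(\D_2)$. Now apply Fubini's theorem on $E^1\times E$.
\end{proof}

Fix a smooth form $\Omega$ on $M$ with $0\le\pi\Omega\le dA$. Let $F$ be $\Omega$-subharmonic, that is, locally the sum of a smooth function and a subharmonic function not identically $-\infty$, with $\mu:=dd^cF+\Omega\ge0$.

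\begin{lemma}\label{lem:jensen}
Let $\psi$ be a chart and $m\ge1$. Suppose that $F\circ\psi\le m$ on $\D_{100}$ and that $F(\psi(t_0))\ge-m$ for some $t_0\in\D_{10}$. Then $\D_{10}$ has mass at most $Cm$ for each of the measures $\psi^*\mu$ and $\psi^*(|\nabla F|\,dA)$.
\end{lemma}

\begin{proof}
The function $f=m+2\cdot10^4-2|t|^2-F\circ\psi$ is nonnegative and superharmonic on $\D_{100}$, and $f(t_0)\le Cm$. By the Riesz decomposition, $f=f_1+f_2$, where $f_1\ge 0$ is the Green potential of the part of the Riesz measure lying in $\D_{20}$, and $f_2\ge0$ is harmonic on $\D_{20}$. The Green function with pole $t_0$ is bounded below on $\D_{20}$, so this part has mass at most $Cm$. It follows that $\int_{\D_{10}}|\nabla f_1|\le Cm$. Harnack's inequality gives $|\nabla f_2|\le Cm$ on $\D_{10}$.
\end{proof}

We can now bound the mass of $\mu$ on a region in whose interior $F$ may be arbitrarily negative.

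\begin{proposition}\label{prop:flux}
Let $U\subset M$ be open, with finitely many components and $|U^1|<\infty$, and let $T\ge1$. Suppose that $F\le T$ on $U^{300}$, and that every point of $\partial U$ is at distance at most $1$ from a point where $F\ge-T$. Then $\mu(U^1)\le CT|U^1|$.
\end{proposition}

\begin{proof}
Take a maximal $2$-separated subset of $U$. The unit balls around its points are disjoint, and the balls of radius $5$ cover $U^3$. Hence $|U^3|\le C|U^1|$ by~\eqref{eq:BG}.

For $n\ge T$, put $F_n=\max(F,-n)$ and $\mu_n=dd^cF_n+\Omega\ge0$. Let $r$ be the distance to a finite set meeting every component of $U$, and put
\[
\beta=\min\bigl(1,(2-\dist(\cdot,U))_+\bigr),\qquad \gamma_j=\min\bigl(1,(j+1-r)_+\bigr).
\]
The product $\beta\gamma_j$ is Lipschitz and has compact support. Integration by parts gives
\[
\int\beta\gamma_j\,d\mu_n\le|U^2|+\int_E|\nabla F_n|\,dA+\int_{E_j}|\nabla F_n|\,dA,
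\]
where $E=\{1\le\dist(\cdot,U)\le2\}$ and $E_j=U^2\cap\{j\le r\le j+1\}$.

Charts centered in $U^3$ have image in $U^{300}$. A point of $E^1$ lies outside $\overline U$ and at distance less than $3$ from $\partial U$, so its chart has a point of $\D_8$ where $F_n\ge-T$. By Lemmas~\ref{lem:jensen} and~\ref{lem:average}, the integral over $E$ is at most $CT|U^3|$. The same lemmas bound the integral over $E_j$ by $Cn|E_j^1|$, which tends to $0$ as $j\to\infty$ because $|U^3|<\infty$. Thus $\mu_n(U^1)\le CT|U^1|$. The result follows, as $\mu_n\to\mu$ weakly and $U^1$ is open.
\end{proof}

\section{Defining the contact function}\label{sec:defining}

\subsection{Notation and basic facts}

To prove Theorem~\ref{thm:main} we may assume that $S$ is exactly the set of zeros and poles of $u$ and $v$. Since $G(u,v)\le H$, we may also assume that $H\ge3$ and $\chi\le H$. Put $Y=X\setminus S$ and $Z=\{x\in Y:u(x)=v(x)=1\}$. The form $du/u$ has at most $\chi$ zeros, so
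\begin{equation}\label{eq:reduction}
G(u,v)\le\#Z+\chi .
\end{equation}
Consider the covering of $Y$ with group $\Z^2$ given by
\[
\widetilde Y=\{(x,z,w)\in Y\times\C^2: u(x)=e^{2\pi iz},\ v(x)=e^{2\pi iw}\}.
\]
The stabilizer of a component contains the vectors $(\ord_xu,\ord_xv)$ with $x\in S$, so it has rank two by independence. Therefore no nonzero polynomial in $z,w$ vanishes on a component of $\widetilde Y$.

By the theorem of Bloch and Landau, the image of a holomorphic function $f$ on $\D_r$ contains a disc of radius $r|f'(0)|/4$. We use this as follows: if the image contains at most $n$ points of each class in $\C/\Z$, then
\begin{equation}\label{eq:bloch}
|f'(0)|\le2n/r .
\end{equation}

We fix the parameters
\[
L=\log H,\qquad d=\lceil10L\rceil,\qquad k=d^2+1,\qquad R=k!\,k\,(16H)^k,
\]
\[
\tau=\frac{1}{2k(48R)^2},\qquad \eta=\frac{(\tau/2)^k}{144R^2}.
\]
Thus $\log R\le CL^3$ and $\log(1/\eta)\le CL^5$. We also put
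\[
\sigma_0=c_1L^2,\qquad\sigma_1=c_2L^2,\qquad T=c_3L^7 .
\]
The large absolute constants $c_1,c_2,c_3$ are chosen in this order, in Propositions~\ref{prop:II}, \ref{prop:growth} and~\ref{prop:separation} respectively. We always require $T\ge\sigma_1+\log k$ and $\sigma_1>\sigma_0$.

\subsection{Osculating spaces and the metric}

Let $V$ be the space of polynomials in $\zeta,\omega$ of degree less than $k$, with the norm
\[
\Bigl\|\sum c_{ab}\zeta^a\omega^b\Bigr\|^2=\sum|c_{ab}|^2\eta^{2(a+b)} .
\]
The functions $h_j=d^jw/dz^j$, $j\ge1$, are rational on $X$. At a point $x\in Y$ where $dz\ne0$, the curve $(z,w)$, translated to the origin, is the graph $\omega=\sum_{j\ge1}h_j(x)\zeta^j/j!$. Restriction to this graph is a surjective linear map
\[
\mathbf M(x):V\longrightarrow\C[\zeta]/(\zeta^k).
\]
Let $\cK_x$ be its kernel. The map $x\mapsto\cK_x$ extends to a holomorphic map from $X$ to a Grassmannian. Let $\Lambda$ be a local nowhere vanishing holomorphic Pl\"ucker vector of $\cK_x^\perp\subset V^*$, and put $\Omega=dd^c\log\|\Lambda\|$.

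\begin{lemma}\label{lem:degree}
We have $\int_X\Omega\le k^2\chi$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the divisor of $dz$ as a section of the canonical bundle twisted by $S$. It is effective of degree $\chi$. Both $h_1$ and the vector field $d/dz$ have poles bounded by $\mathcal E$, so by induction the poles of $h_j$ are bounded by $2j\mathcal E$. Give $h_j$ weight $j$. In the monomial bases, the entries in the row of $\mathbf M$ indexed by $\zeta^i$ are polynomials of weight at most $i$ in the $h_j$. The maximal minors thus have poles bounded by $k(k-1)\mathcal E$. This bounds the degree of the Pl\"ucker map, which is $\int_X\Omega$.
\end{proof}

We apply Lemma~\ref{lem:metric} to the form $\theta$ defined locally by $f=\Lambda\otimes(1,u^{1/H})\otimes(1,v^{1/H})$. In a coordinate $t$ centered at a point of $S$, its density is $O(|t|^{2/H-2})$, so the hypothesis holds. Moreover $\int_Y\theta\le k^2\chi+2$. We multiply all lengths in the resulting metric by $10^6$, and from now on we use this metric on $Y$ and on its coverings. It satisfies
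\begin{equation}\label{eq:area}
|\kappa|\le10^{-6},\qquad\pi\Omega\le dA,\qquad 1\le|Y|\le CL^4\chi .
\end{equation}
The factor $(1,u^{1/H})$ contributes to $\pi\theta$ the area form of the length element $\pi|dz|/(H\cosh(2\pi\im z/H))$. Hence $|dz|\le10^{-4}H\,ds$ wherever $|\im z|\le H$, and similarly for $w$. It follows that
\begin{equation}\label{eq:short}
\text{$z$ and $w$ vary by at most $H$ along paths of length $\le1000$ starting in $Z$.}
\end{equation}

\subsection{Points of types I, II and III}

Let $\cP$ be the set of irreducible polynomials in $\Z[z,w]$ of degree at most $d$ which have a zero in $\Z^2$ and whose leading coefficient, in the graded lexicographic order, is positive. The group $\Z^2$ acts on $\widetilde Y\times\cP$ by translating both the point and the curve. The quotient
\[
\cY=(\widetilde Y\times\cP)/\Z^2
\]
is a disconnected covering of $Y$, and each of its components is a normal covering. A point $y\in\cY$, represented by $((x,z,w),P)$, is determined by $x$ and the polynomial
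\[
p_y(\zeta,\omega)=P(z+\zeta,w+\omega)\in V .
\]
Put $\phi(y)=p_y(0,0)$, and let $\sigma(y)$ be the logarithm of the largest modulus of a coefficient of $p_y$. A translation by a vector with coordinates of modulus at most $b$ increases $\sigma$ by at most
\begin{equation}\label{eq:translate}
d\log(1+b)+2\log(d+1).
\end{equation}

\begin{definition}
The \emph{contact function} on $\cY$ is $F(y)=\log\dist(p_y,\cK_x)$.
\end{definition}

This is a version of the contact functions of Ahlfors~\cite{Ahl}; jets are also used to study intersections in higher codimension in~\cite{Yam}. We have $e^F=\|\iota_{p_y}\Lambda\|/\|\Lambda\|$, where $\iota$ denotes contraction. The holomorphic vector $\iota_{p_y}\Lambda$ can vanish only where $\phi=0$, and $\phi$ vanishes on no component. Thus $e^F$ is continuous and $F$ is $\Omega$-subharmonic. We write $\mu=dd^cF+\Omega$. Note also that
\begin{equation}\label{eq:upper}
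F\le\log\|p_y\|\le\sigma+\log k .
\end{equation}

For $x\in Z$, let $D_x\subset X$ be the component of $u^{-1}(\exp(2\pi i\D_{1/2}))$ containing $x$.

\begin{definition}\label{def:types}
A point $x\in Z$ is of \emph{type I} if $D_x$ contains a point of $S$ or a ramification point of $u$, or if $|D_x|\ge1/100$. A point $x\in Z$ not of type I is of \emph{type III} if there is $y\in\cY$ above $x$ such that
\[
\phi(y)=0,\qquad\sigma(y)\le\sigma_0,\qquad F<-T\ \text{ on }\overline{B(y,1)} .
\]
We call such a $y$ a \emph{witness}. The remaining points of $Z$ are of \emph{type II}.
\end{definition}

If $x$ is not of type I, the branch of $z$ vanishing at $x$ identifies $D_x$ with $\D_{1/2}$. These discs are pairwise disjoint. For $y\in\cY$ above such an $x$, we denote by $D'_y$ the lift through $y$ of the subdisc $|z|<1/4$.

\section{Properties of the contact function}\label{sec:contact}

A zero of $\phi$ is usually not a pole of $F$. We first show that it nevertheless contributes a definite mass to $\mu$. We need the following lemma, proved in Appendix~\ref{app:dominant}.

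\begin{lemma}\label{lem:dominant}
Let $j\ge0$ and $0<\tau\le1$. Let $f$ be holomorphic on $\D_{(2j+1)\tau}$. Suppose that $f^{(j)}$ has no zeros and that $|f^{(i)}|\le(\tau/2)^j|f^{(j)}|$ for all $i<j$. Then $f(0)\ne0$.
\end{lemma}

\begin{proposition}\label{prop:mass}
Let $x\in Z$ be of type II or III, and let $y\in\cY$ lie above $x$, with $\phi(y)=0$. Then $ds\le|dz|$ on $D'_y$, and $\mu(D'_y)\ge1/4$.
\end{proposition}

\begin{proof}
Write $ds^2=\rho|dz|^2$ on $D_x$. Then $\Delta\rho\ge\rho\Delta\log\rho=-2\kappa\rho^2\ge-\rho^2$. The mean value inequality~\cite[Lemma~4.3.2]{MS} states that a nonnegative $C^2$ function on $\D_r$ with $\Delta\rho\ge-\rho^2$ and $\int\rho<\pi/8$ satisfies $\rho(0)\le\frac{8}{\pi r^2}\int\rho$. Applied on discs of radius $1/4$, it gives $\rho\le1$ for $|z|<1/4$.

We next compare $F$ with the derivatives of $\phi$ with respect to $z$. On $D'_y$ we claim that
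\begin{equation}\label{eq:compare}
\tfrac12e^F\le\max_{j<k}\eta^j|\phi^{(j)}|\le Re^F .
\end{equation}
At a point $y'\in D'_y$, the polynomial $p_{y'}$ is congruent to $\sum_{j<k}\phi^{(j)}(y')\zeta^j/j!$ modulo the kernel of $\mathbf M$. This gives the first inequality. Since $v$ takes each value at most $H$ times, \eqref{eq:bloch} gives $|dw/dz|\le16H$ for $|z|\le3/8$. Hence every $q\in V$ is bounded by $k(16H)^k\|q\|$ on the part $|\zeta|\le\eta$ of the graph centered at $y'$. Take for $q$ the representative of $p_{y'}$ of least norm. Cauchy's estimates then give the second inequality.

Suppose that $\mu(D'_y)<1/4$. The function $F+|z|^2/2$ is subharmonic and bounded above on $\D_{1/4}$, with Riesz mass less than $1/2$. Write it as $\re a+\gamma$, with $a$ holomorphic and $\gamma\le0$ a Green potential. For $0<r<1$, the mean of $\gamma$ on $|z|=r/4$ is at least $\frac12\log r$. By~\eqref{eq:compare}, the holomorphic functions $g_j=\eta^j\phi^{(j)}e^{-a}$, $j<k$, satisfy
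\[
\tfrac13e^{\gamma}\le\max_j|g_j|\le R .
\]
Take $r=(24R)^{-2}$. For some $j$, we have $|g_j|\ge\sqrt r/3$ at a point of the circle $|z|=r/4$. By the Schwarz lemma, $g_j$ varies by at most $4Rr$ on the disc $|z|\le r/4=2k\tau$. Thus $|g_j|\ge1/(144R)$ on this disc. There $\phi^{(j)}$ has no zeros, and for $i<j$
\[
|\phi^{(i)}|\le144R^2\eta\,|\phi^{(j)}|\le(\tau/2)^j|\phi^{(j)}| .
\]
Lemma~\ref{lem:dominant} gives $\phi(y)\ne0$, a contradiction.
\end{proof}

The second property comes from the integrality of resultants. It says that two different curves in $\cP$ cannot both be very close to the same osculating space.

\begin{proposition}\label{prop:separation}
If $c_3$ is large enough in terms of $c_2$, the projection $\cY\to Y$ is injective on the set $\{\sigma<\sigma_1,\ F<-T\}$.
\end{proposition}

\begin{proof}
Suppose that two points of this open set lie above the same $x$. Moving $x$ slightly, we may assume that $dz\neq0$ at $x$. The corresponding polynomials $p,q\in V$ are translates, by the same vector, of distinct elements $P,Q\in\cP$. These are coprime.

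Let $r_1(\zeta)$ be the resultant of $p$ and $q$ with respect to $\omega$. If neither involves $\omega$, take instead their resultant with respect to $\zeta$. In both cases $r_1$ is a translate of a nonzero integer polynomial of degree at most $2d^2$, so its leading coefficient has modulus at least $1$. Choose $\rho_1\in[1,2]$ at distance at least $1/(5d^2)$ from the moduli of its roots. Then $|r_1|\ge(5d^2)^{-2d^2}$ on $|\zeta|=\rho_1$. Expanding the Sylvester determinant gives $r_1=ap+bq$, with $|a|,|b|\le e^{Cd\sigma_1}$ for $|\zeta|,|\omega|\le2$. Exchanging the variables gives a second radius $\rho_2$. On the whole boundary of $\D_{\rho_1}\times\D_{\rho_2}$ we obtain
\[
\max(|p|,|q|)\ge e^{-Cd\sigma_1}.
\]

Since $F<-T$ at both points, there are $p_1,q_1\in\cK_x$ with $\|p-p_1\|,\|q-q_1\|<e^{-T}$. On the closed bidisc, these differences are bounded by $k(2/\eta)^ke^{-T}$. As $k\log(2/\eta)\le CL^7$, this is less than $e^{-Cd\sigma_1}$ for large $c_3$. By Rouch\'e's theorem for holomorphic maps~\cite{AY}, the common zeros of $p_1,q_1$ in the bidisc are isolated, and their total multiplicity equals that of $p,q$. By B\'ezout's theorem it is at most $d^2$. But $p_1,q_1\in\cK_x$, so their local algebra at the origin surjects onto $\C[\zeta]/(\zeta^k)$. This contradicts $k=d^2+1$.
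\end{proof}

Finally we show that the size $\sigma$ remains small throughout a region of close contact. Let
\[
O=\{y\in\cY:\ \sigma<\sigma_1\text{ and }F<-T\text{ on }\overline{B(y,1)}\}.
\]
This set is open, because closed balls are compact. By Proposition~\ref{prop:separation}, $O^1$ injects into $Y$. In particular,
\begin{equation}\label{eq:O}
|O^1|\le|Y| .
\end{equation}

\begin{proposition}\label{prop:growth}
If $c_2$ is large enough in terms of $c_1$, then every witness $y_0$ lies in $O$, and the component $W$ of $O$ containing $y_0$ satisfies $\sigma<\sigma_1$ on $W^{300}$.
\end{proposition}

\begin{proof}
The constants $C$ in this proof do not depend on $c_1,c_2,c_3$. By~\eqref{eq:short} and~\eqref{eq:translate}, $\sigma\le\sigma_0+CL^2$ on $\overline{B(y_0,1)}$. So $y_0\in O$ if $c_2$ is large.

Let $M$ be the component of $\cY$ containing $W$. Let $\lambda$ be a holomorphic function on $M$ with $e^{2\pi i\lambda}=u^av^b$, where $(a,b)\in\Z^2\setminus\{0\}$, and put $H'=(|a|+|b|)H$. We claim that
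\begin{equation}\label{eq:osc}
|\lambda-\lambda(y_0)|\le CH'|Y|\quad\text{on }W^{300}.
\end{equation}

Let $y\in W$. The ball $B(y,1)$ injects into $Y$, so its images under the deck transformations of $M$ are pairwise disjoint. If a fiber of $M\to Y$ has $n$ points in $B(y,302)$, then $n$ of these images lie in $B(y,605)$. Thus $n\le C$ by~\eqref{eq:BG}. The nonconstant function $u^av^b$ has degree at most $H'$, so on $B(y,302)$ the function $\lambda$ takes at most $CH'$ values in each class modulo $\Z$. Applying~\eqref{eq:bloch} in the unit discs of the charts, we get $|d\lambda|\le CH'\,ds$ on $W^{300}$.

Let $c=\re\lambda(y)$, with $y\in W$, be a regular value of $\re\lambda$. Along the level curve through $y$ the function $\im\lambda$ is strictly monotone. So this curve is not a circle, and it leaves the compact set $\overline{B(y,1)}$. Its length in $W^1$ is therefore at least $1$. By the coarea formula and~\eqref{eq:O}, the interval $\re\lambda(W)$ has length at most
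\[
\int_{W^1}|\nabla\re\lambda|\,dA\le CH'|Y| .
\]
The same holds for $\im\lambda$. Together with the bound for $d\lambda$, this proves~\eqref{eq:osc}.

Now $M$ is a component of the quotient of $\widetilde Y$ by the stabilizer in $\Z^2$ of some $P\in\cP$. If the stabilizer is trivial, $z$ and $w$ are functions on $M$. We apply~\eqref{eq:osc} to both and use~\eqref{eq:translate}. If the stabilizer is not trivial, $P$ is a polynomial in a primitive integer linear form. Being irreducible with an integer zero, it is linear. Then $p_y=a\zeta+b\omega+\phi(y)$ with $|a|,|b|\le e^{\sigma_0}$, and we apply~\eqref{eq:osc} to $\lambda=\phi$. By~\eqref{eq:area} and $\chi\le H$ we have $\log|Y|\le CL$. So in both cases $\sigma\le\sigma_0+CL^2$ on $W^{300}$, and it suffices to take $c_2>c_1+C$.
\end{proof}

\section{Counting the common zeros}\label{sec:count}

\subsection{Type I}

\begin{proposition}\label{prop:I}
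There are at most $CL^4\chi$ points of type I.
\end{proposition}

\begin{proof}
Let $D$ be a component of the preimage under $u$ of the topological disc $\exp(2\pi i\D_{1/2})$. If the total ramification of $u$ in $D$ is $b$, then the degree of $u$ on $D$ is at most $b+1$, by the Riemann--Hurwitz formula. The numbers $b$ add up to at most $\chi$. So the components with $b\ge1$ contain at most $2\chi$ points of $Z$. Every other component contains at most one point of $Z$. At most $\#S\le3\chi$ of them meet $S$, and at most $100|Y|$ have area $\ge1/100$.
\end{proof}

\subsection{Type II}

\begin{proposition}\label{prop:II}
If $c_1$ is large enough, there are at most $CL^{12}\chi$ points of type~II.
\end{proposition}

\begin{proof}
Let $\psi$ be the chart at a point of $Z^1\subset Y$, and let $Z'$ be the finite set of $t\in\D_2$ such that $\psi(t)$ is of type II. By Lemma~\ref{lem:average} and~\eqref{eq:area}, it suffices to show that $\#Z'\le CdT$. By~\eqref{eq:short}, we can lift $\psi$ to $\widetilde Y$ so that $|z|,|w|\le H$ on $\D_{100}$. Both functions take integer values on $Z'$.

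Put $n=\binom{d+2}{2}$ and $m=\lfloor n/2\rfloor\ge d^2/4$. Siegel's lemma~\cite{BG} states that a homogeneous system of at most $n/2$ linear equations in $n$ unknowns, with integer coefficients bounded by $B\ge1$, has a nonzero integer solution bounded by $nB$. It yields a nonzero $P\in\Z[z,w]$, of degree at most $d$ and with coefficients bounded by $nH^d$, which vanishes at $\min(m,\#Z')$ points of $Z'$. Suppose that $\#Z'>m$. Dividing by the corresponding Blaschke product on $\D_{100}$, we find on $\D_2$
\[
|P(z,w)|\le n^2H^{2d}\,20^{-m}<1 .
\]
The values of $P$ on $Z'$ are integers. Hence in either case $P$ vanishes on all of $Z'$.

The polynomial $P$ has at most $d$ nonconstant irreducible factors. By the multiplicativity of the Mahler measure~\cite{BG}, their coefficients are bounded by $4^dn^2H^d$. Let $Q$ be a factor vanishing at some $t_1\in Z'$; up to sign, $Q\in\cP$. It defines a lift $\psi_Q:\D_{100}\to\cY$ of $\psi$. By~\eqref{eq:translate}, we can choose the absolute constant $c_1$ so that $\sigma\circ\psi_Q\le\sigma_0$. Then $F\circ\psi_Q\le T$ by~\eqref{eq:upper}.

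Since $\psi(t_1)$ is not of type III, the point $\psi_Q(t_1)$ is not a witness. So $F\ge-T$ at some point within distance $1$ of it, and lifting a shortest path gives $t_0\in\D_{4}$ with $F(\psi_Q(t_0))\ge-T$. Lemma~\ref{lem:jensen} now gives $(\psi_Q^*\mu)(\D_{10})\le CT$.

Let $t\in Z'$ be a zero of $Q$ and $y=\psi_Q(t)$. The radii of $D'_y$ have length at most $1/4$, so the local inverse of $\psi_Q$ at $t$ continues to a map $D'_y\to\D_3$. The images obtained for different $t$ are disjoint: either they lie above disjoint discs in $Y$, or they come from different inverse branches of $\psi$ on the same disc. Each has mass at least $1/4$ by Proposition~\ref{prop:mass}. Thus $Q$ has at most $CT$ zeros in $Z'$.
\end{proof}

\subsection{Type III}

\begin{proposition}\label{prop:III}
There are at most $CL^{11}\chi$ points of type III.
\end{proposition}

\begin{proof}
Choose a witness for each point of type III, and let $U$ be the union of the finitely many components of $O$ which contain them. By Proposition~\ref{prop:growth} and~\eqref{eq:upper}, we have $\sigma<\sigma_1$ and $F\le T$ on $U^{300}$. A point $y\in\partial U$ is not in $O$. As $\sigma<\sigma_1$ on $\overline{B(y,1)}$, this ball contains a point where $F\ge-T$. Proposition~\ref{prop:flux} and~\eqref{eq:O} give
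\[
\mu(U^1)\le CT|Y|\le CL^{11}\chi .
\]
The discs $D'_y$ of the chosen witnesses are pairwise disjoint. By Proposition~\ref{prop:mass}, each of them lies in $U^1$ and has mass at least $1/4$.
\end{proof}

The three propositions and~\eqref{eq:reduction} prove Theorem~\ref{thm:main}.

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
The coordinates $u,v$ on the normalization are independent and have degree at most $\delta$. The multiplicity of $\Gamma$ at $(a,b)$ is the sum of $\min(\ord_x(u-a),\ord_x(v-b))$ over the points $x$ above it. The two quantities in the statement are therefore $G(u^N,v^N)$ and $G(u/a,v/b)$.
\end{proof}

The reduction in the next proof is that of Corvaja and Zannier~\cite{CZ08,CZ11}.

\begin{proof}[Proof of Corollary~\ref{cor:abcd}]
Since $1+u+v$ has at most $2H$ zeros, we may assume that $H>\chi$. The function $h=(dv/v)/(du/u)$ is nonconstant, of degree at most $\chi$. Put $\alpha=h/(1-h)$ and $\beta=1/(h-1)$, so that $1+\alpha+\beta=0$ and $\alpha+h\beta=0$. Enlarge $S$ by the zeros of $du/u$ and by $h^{-1}\{0,1,\infty\}$; this adds at most $4\chi$ points. At a multiple zero outside the new set we have $1+u+v=u+hv=0$. Hence $u_1=u/\alpha$ and $v_1=v/\beta$ both equal $1$ there.

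It remains to check that $u_1,v_1$ are independent, as their degrees are at most $2H$. The two identities for $\alpha,\beta$ give $\alpha\,du_1/u_1+\beta\,dv_1/v_1=0$. Since $\alpha/\beta=-h$ is nonconstant, a second relation with constant coefficients would force $du_1=dv_1=0$. Then $H=\deg h\le\chi$, which we excluded.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:metric}}\label{app:metric}

We combine the method of sub- and supersolutions, as in~\cite{KW}, with the maximum principle argument of the Ahlfors--Schwarz lemma.

\begin{proof}
In a local coordinate, let $\rho_0$ be the area density of the complete metric of curvature $-1$, and let $\rho_1=\|f\wedge f'\|^2/\|f\|^4$ be the density of $\pi\theta$. We have $\Delta\log\rho_0=2\rho_0$ and $\Delta\log\|f\|=2\rho_1$. Since $\log\|f\wedge f'\|$ is subharmonic,
\[
\Delta\log\rho_1\ge-8\rho_1\quad\text{where }\rho_1>0 .
\]
The function $q=\rho_1/\rho_0$ is smooth on $Y$ and tends to $0$ at $S$. With $\Delta_0$ the hyperbolic Laplacian, consider the equation
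\begin{equation}\label{eq:liouville}
\Delta_0\varphi=2e^\varphi-2-10q .
\end{equation}
The constants $0$ and $\log(1+5\sup q)$ are a subsolution and a supersolution. Solve the Dirichlet problem with boundary value $0$ on an exhaustion of $Y$, and pass to a convergent subsequence by interior estimates. This gives a smooth solution $\varphi$ between the two constants. The metric with density $\rho=e^\varphi\rho_0$ is complete, and $\Delta\log\rho=2\rho-10\rho_1$.

The ratio $\rho_1/\rho$ tends to $0$ at $S$, so it attains a positive maximum. At that point $0\ge\Delta\log(\rho_1/\rho)\ge2\rho_1-2\rho$. Thus $\rho_1\le\rho$ everywhere, and the curvature $\kappa=-1+5\rho_1/\rho$ lies in $[-1,4]$.

Finally, cut off each cusp by a fixed smooth function of the hyperbolic depth, translated to infinity. These cutoffs have bounded Laplacians, supported on sets whose area tends to $0$. As $\varphi$ and $\Delta_0\varphi$ are bounded, the integral of $\Delta_0\varphi$ vanishes. The hyperbolic area is $2\pi\chi$, so integrating~\eqref{eq:liouville} gives the formula for $|Y|$.
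\end{proof}

\section{Proof of Lemma~\ref{lem:dominant}}\label{app:dominant}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. Let $j\ge1$, and put $\delta=(\tau/2)^j$, $g=f^{(j-1)}$ and $q=g/g'$. The function $q$ is holomorphic and $|q|\le\delta$. By Cauchy's estimate, $|q'|\le\delta/\tau<1$ on $\D_{2j\tau}$. At a zero of $g$ we would have $q'=1$. So $g$ and $q$ have no zeros in $\D_{2j\tau}$.

Let $t_0\in\D_{(2j-1)\tau}$, and let $\gamma:[0,\tau]\to\D_{2j\tau}$ be the path from $t_0$ with $\gamma'=-q(\gamma)/|q(\gamma)|$. Along it, $|g|$ decreases at the rate $|g'|$. Hence $\int_\gamma|g'|\,|dt|\le|g(t_0)|$, and there is a point $t_1$ on $\gamma$ with $|g'(t_1)|\le|g(t_0)|/\tau$. For $i<j-1$, both $|f^{(i)}|$ and $|f^{(i+1)}|$ are at most $\delta|g'|$. Therefore
\[
|f^{(i)}(t_0)|\le\delta|g'(t_1)|+\delta\int_\gamma|g'|\,|dt|\le\frac{2\delta}{\tau}|g(t_0)|=(\tau/2)^{j-1}|f^{(j-1)}(t_0)| .
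\]
So the hypotheses hold with $j-1$ in place of $j$.
\end{proof}

\end{document}
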